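\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,enumerate}
\usepackage[height=22.5cm,width=15cm]{geometry}

\newcommand{\parag}[1]{\paragraph{\sc #1.}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fin}{\hfill$\blacksquare$}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{On the volume and the discriminant\\ of a non-singular form.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We extend Bean's isoperimetric inequality for binary forms to any number of variables. If $F$ is a non-singular real form of degree $d>n$ in $n$ variables, the volume of $\{|F|\le 1\}$ is at most $C(n,d)\,|\Disc\,F|^{-1/(d(d-1)^{n-1})}$. The exponent and the range $d>n$ are both optimal. The proof rests on a sharp lower bound for the order of the discriminant along a degeneration of hypersurfaces, which also holds in the Calabi--Yau case $d=n$.

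\bigskip

AMS Classification (2020): 11D75, 14J70, 14G22, 14B05.

\tableofcontents

\section{Introduction.}

\subsection{The order of the discriminant along a degeneration.}

Let $F$ be a form of degree $d\ge 3$ in $n$ variables. Put
$$\Disc\,F:=\Res\Big(\frac{\partial F}{\partial x_1},\dots,\frac{\partial F}{\partial x_n}\Big),\qquad \kappa:=\frac{1}{d(d-1)^{n-1}}.$$
Up to a constant factor, $\Disc$ is the classical discriminant. We call $F$ non-singular when $\Disc\,F\ne0$. For real $F$ we are interested in
$$V(F):=\vol\,\{x\in\R^n\ :\ |F(x)|\le 1\}.$$
For $n=2$ this area governs Mahler's asymptotic count of the solutions of a Thue inequality [M.33]. The following result is proved in [B.94].

\begin{prop}[Bean]
A binary form of degree $d\ge3$ with classical discriminant $D_F\neq0$ satisfies $|D_F|^{1/(d(d-1))}\,V(F)\le 3B(\frac13,\frac13)$.
\end{prop}

Bean and Thunder [B-T.96] obtained an analogue for decomposable forms, that is, for products of linear forms. The later work on these volumes in [T.01] and [S.24] also concerns decomposable forms. For $n\ge3$ such forms are always singular, and we have not found in the literature any extension of Bean's inequality to non-singular forms. We obtain it here from a statement on one-parameter families.

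Let $F\in\C[[t]][x_1,\dots,x_n]$ be a form of degree $d$ with $\Disc\,F\ne0$. It defines a divisor $\mathcal X$ in $\mathcal P:=\mathbb P^{n-1}_{\C[[t]]}$. Let $\mathcal P_0$ be the special fibre, and set
$$\gamma(F):=\sup\big\{s\in\R\ :\ (\mathcal P,\ \tfrac nd\,\mathcal X+s\,\mathcal P_0)\ \text{is log canonical}\big\}.$$
We say that $F$ has \emph{potential good reduction} if, after a finite extension of $\C((t))$, a linear change of variables and a multiplication by a scalar, it has integral coefficients and unit discriminant.

\begin{thm}\label{technique}
If $d\ge n\ge 3$, then
$$\mathrm{ord}_t\,\Disc\,F\ \ge\ d(d-1)^{n-1}\,\big(1-\gamma(F)\big).$$
Equality holds if and only if $F$ has potential good reduction.
\end{thm}

There is no hypothesis on the special fibre of $\mathcal X$. It may be non-reduced, or have a singular locus of any dimension.

\subsection{Some consequences.}

\subsubsection{Reminders.}

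The polynomial $\Disc$ has integer coefficients and degree $n(d-1)^{n-1}$. For $g\in GL_n$ one has $\Disc(F\circ g)=(\det g)^{1/\kappa}\,\Disc\,F$; see [G-K-Z.94], ch.~13. So $V(F)\,|\Disc\,F|^{\kappa}$ is invariant under $GL_n(\R)$ and under scalars, and no exponent other than $\kappa$ can give a bounded product. In polar coordinates,
\begin{equation}\label{polar}
V(F)=\frac{1}{n\log 2}\int_{1\le\|x\|\le2}|F(x)|^{-n/d}\,dx .
\end{equation}
Hence, when $d\le n$, every non-singular form with a non-trivial real zero has $V(F)=\infty$.

\subsubsection{The main results.}

\begin{thm}\label{volume}
For $d>n\ge 3$ there is a constant $C(n,d)$ such that every non-singular real form $F$ of degree $d$ in $n$ variables satisfies
$$V(F)\ \le\ C(n,d)\ |\Disc\,F|^{-\kappa}.$$
\end{thm}

\begin{cor}
For $d>n\ge3$, one has $V(F)\le C(n,d)$ for every non-singular form with integer coefficients, and $V(F)\to0$ as $|\Disc\,F|\to\infty$.
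\end{cor}

Unlike Bean's proof, ours does not give the value of the constant.

The threshold $\gamma(F)$ is computed by a valuation, which we view as a thin curved tube on which $F$ is small. The discriminant measures the size of the set on which the gradient of $F$ is small. Passing from $F$ to its gradient causes a loss, because the tube is thin. Two gains make up for it. In section 2 we find points where the gradient is smaller than Cauchy's estimate predicts, by following a polar curve. In section 3 we use the curvature of the tube, by interpolating along a simplex whose vertices lie on it.

Several tools are borrowed. The description of $\gamma(F)$ by derivations is a form of the weight function of Kontsevich--Soibelman and Musta\c t\u a--Nicaise [M-N.15], and of Temkin's K\"ahler seminorm [Te.16]. Lemma \ref{det} is a version of the DeMarco--Rumely formula [D-R.07] for the transfinite diameter. The estimation of such determinants by leading coefficients goes back to Zaharjuta [Z.75]. The model for an inequality between a threshold and a multiplicity is that of de Fernex--Ein--Musta\c t\u a [dF-E-M.04]. For other inequalities on one-parameter families of hypersurfaces, comparing the Griffiths and GIT heights, see [P.26].

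\section{The extremal point.}

\subsection{Reminders.}

Let $k=\C((t))$, with the valuation $v$ normalised by $v(t)=1$. We fix compatible rational powers $t^r$. In a valued extension of $k$, we write $\OO$ for the valuation ring and $\mm$ for its maximal ideal, and a bar denotes reduction. The valuation of a vector or a matrix is the least valuation of its entries. We put $B(x,r):=x+t^r\OO^n$.

\parag{R.1} A \emph{Gauss field} is the completed algebraic closure $K$ of a field $k(\zeta_1,\dots,\zeta_r)$ with its Gauss valuation. So $v(\zeta_i)=0$ and the $\bar\zeta_i$ are algebraically independent over $\C$. We write $K\{\zeta\}$ for the Gauss field with one more variable.

A $k$-derivation $D$ of $K$ is \emph{bounded} if $v(Da)\ge v(a)$ for all $a$. The derivations $\partial/\partial\zeta_i$ are bounded, because in residue characteristic $0$ finite extensions are obtained from unramified extensions and roots of $t$. They form an $\OO$-basis of the bounded derivations. A bounded derivation extends to $K\{\zeta\}$ by $D\zeta=0$.

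If $D_1,\dots,D_s$ are bounded and $y\in\mm^s$, the Taylor series
$$\sigma_y(a):=\sum_{m\in\mathbb N^s}\frac{y^m}{m!}\,D_1^{m_1}\cdots D_s^{m_s}a$$
defines a ring homomorphism, and $v(\sigma_ya-a)\ge v(a)+v(y)$. So $\sigma_y$ is an isometric automorphism of $K$. It is trivial on the residue field and fixes every element killed by all the $D_i$.

For a power series $h$ in one variable with bounded coefficients, $\inf_{y\in\mm}v(h(y))$ is the infimum of the valuations of the coefficients. This \emph{Gauss valuation} is additive on products. The same holds for polynomials on a closed disc.

\parag{R.2} Let $h$ be a non-constant rational function on a smooth projective curve over a Gauss field $L$. We use two standard facts on the associated Berkovich curve; see [Be.90], ch.~3 and 4.
\begin{enumerate}[(a)]
\item Each connected component of the inverse image of a closed disc by $h$ maps onto this disc. It is path connected, and remains so when finitely many $L$-points are removed.
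\item The boundary of the open disc $\{v>r\}$ of the affine line is the Gauss point of $\{v\ge r\}$. So if $r\in\mathbb Q$, and a path starts in $\{v(h)>r\}$ and leaves this set, its first exit point is represented by an $L\{\zeta\}$-point of the curve at which $h=t^r\zeta$.
\end{enumerate}

\subsection{The situation considered.}

From now on $d\ge n\ge3$. Let $F_0$ be a non-singular form over $k$. A \emph{frame} $(x,D)$ is a point $x\in K^n$ over a Gauss field, with bounded derivations $D_1,\dots,D_n$ such that $\det(D_ax_b)\ne0$. Then $F_0(x)\neq0$. Put
$$A(x,D):=v\big(\det(D_ax_b)\big),\qquad m(F_0):=\inf_{(x,D)}\Big[A(x,D)-\frac nd\,v(F_0(x))\Big].$$

\begin{lemma}\label{min}
If $F_0$ has coefficients in $\C[[t]]$, then $m(F_0)=\gamma(F_0)-1$. The infimum is attained at a point $p$ such that $k(p)$ is discretely valued, with residue field of transcendence degree $n$. We may choose $p$ so that it also minimises $v(F_0(x))-d\,v(x)$ among the frames which attain the infimum.
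\end{lemma}

\parag{Proof} Take a log resolution of $(\mathcal P,\mathcal X+\mathcal P_0)$ which is an isomorphism on the generic fibre. Let $E_i$ be the components of the total transform. Let $N_i$ and $M_i$ be the orders of $t$ and $F_0$ along $E_i$, and $a_i$ the log discrepancy of $E_i$ for $(\mathcal P,\frac nd\mathcal X)$. The horizontal component has $N_i=0$, $M_i=1$ and $a_i=1-n/d\ge0$. So $\gamma:=\gamma(F_0)$ is the minimum of $a_i/N_i$ over the vertical components.

Both quantities to be minimised are unchanged when $x$ is multiplied by $t^r$. So assume $v(x)=v(x_n)=0$. Let $y_i$ be equations of the components through the centre of $[x]$ on the resolution. Then $\sum N_iv(y_i)=1$ and $v(F_0(x))=\sum M_iv(y_i)$.

The form $dx_1\wedge\dots\wedge dx_n$ is the product of $\prod y_i^{a_i+nM_i/d-N_i}$, of $dx_n/x_n$, and of a generator of the relative logarithmic $(n-1)$-forms, up to a unit. Logarithmic forms take integral values on bounded derivations. Hence
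$$A(x,D)-\frac nd\,v(F_0(x))\ \ge\ \sum a_i\,v(y_i)-1\ \ge\ \gamma-1 .$$
Equality is reached when $[x]$ is the divisorial point of a vertical $E_i$ with $a_i=\gamma N_i$, when $x_n$ is a new Gauss variable, and when $D$ is a basis of the bounded derivations. Conversely, equality forces $a_i=\gamma N_i$ for all components through the centre. It remains to choose, among the vertical components with $a_i=\gamma N_i$, one with least $M_i/N_i$. \fin

\bigskip

The number $\kappa\,v(\Disc\,F_0)+m(F_0)$ is unchanged by finite extensions of $k$, by linear changes of variables, and by multiplication of $F_0$ by a scalar. Theorem \ref{technique} says that it is $\ge0$, and that it vanishes exactly in the case of potential good reduction.

Fix $p$ as in the lemma. Replace $k$ by a finite extension so that $k$ and $k(p)$ have the same value group. Choose coordinates which are orthonormal for the valuation $\ell\mapsto v(\ell(p))$ on linear forms, and rescale $F_0$. We then have
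\begin{equation}\label{norm}
p\in\OO^n,\qquad \bar p_1,\dots,\bar p_n\ \text{linearly independent over }\C,\qquad v(F_0(p))=0 .
\end{equation}
Put $A:=m(F_0)$. The choice of $p$ gives the following extremal property.

\bigskip

(E) \quad For $\varepsilon>0$, there is no frame with $x\in\OO^n$, $v(F_0(x))\ge-\varepsilon$ and $A(x,D)\le A-\varepsilon$.

\bigskip

For $d>n$ this follows from the definition of $A$. For $d=n$, such a frame would attain the infimum, with $v(F_0(x))=-\varepsilon$. By (\ref{norm}), every linear form $\ell$ over $k$ satisfies $v(\ell(x))\ge v(\ell(p))$. Applied to the original coordinates, this contradicts the second minimality in lemma \ref{min}.

The vectors $Dp$, for $D$ bounded, form a lattice $T\subset\OO^n$ whose determinant has valuation $A$. It contains $p$. Otherwise $\zeta p$, with $\zeta$ a new variable, would carry a frame with smaller $A(x,D)$. So there is a basis $\epsilon_1,\dots,\epsilon_n$ of $\OO^n$, and there are bounded derivations $D_a$, with
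$$D_ap=t^{w_a}\epsilon_a,\qquad w_1\ge\dots\ge w_n=0,\qquad \epsilon_n=p,\qquad A=\sum w_a .$$
Adding to $\epsilon_a$ an integral multiple of $\epsilon_b$, for $b>a$, does not change $T$. So, after permuting the coordinates, we may assume that $\epsilon_1,\dots,\epsilon_a$ span the same lattice as the first $a$ coordinate vectors $\mathbf e_1,\dots,\mathbf e_a$, for every $a$. Put
$$\alpha:=w_1-w_2,\qquad \beta:=w_2-w_3 .$$

Let $\mathcal B$ be the lattice of forms $G$ of degree $d$ over $k$ with $v(G(p))\ge0$. Since $T\supset t^{w_1}\OO^n$, every polynomial $H$ over $k$ satisfies $v(\nabla H(p))\ge v(H(p))-w_1$. Therefore
\begin{equation}\label{stable}
G\in\mathcal B\ \Longrightarrow\ (t^{w_1}x_n)^{|\nu|}\,\partial^\nu G\in\mathcal B\quad\text{for every multi-index }\nu .
\end{equation}
As $p_n$ is a unit, $v(G)\ge0$ on $B(p,w_1)$ for $G\in\mathcal B$.

If $w_1=0$, then $A=0$ and $F_0$ has integral coefficients. So $v(\Disc\,F_0)\ge0$, and equality means good reduction. {\bf We assume from now on that $w_1>0$.}

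Finally we replace $F_0$ by the generic element of $\mathcal B$. Let $(G_i)$ be a basis of $\mathcal B$, let $\xi_i$ be new Gauss variables, and put
$$F:=\sum\xi_iG_i .$$
Then $v(\Disc\,F_0)\ge v(\Disc\,F)$. We denote by $k'\subset L$ the Gauss fields generated by $k(\xi)$ and $k(\xi,p)$. The $D_a$ act on $L$ and kill $k'$.

\subsection{Points where the gradient is small.}

\begin{defn}\label{node}
Let $\rho\ge w_3$ and $r\ge w_1$. A point $x$ with coordinates in a Gauss field over $L$ is a {\bf node of type $(\lambda,r,\rho)$} if:
\begin{enumerate}[(1)]
\item $x=p$ or $v(x-p)>w_3$;
\item $v(\nabla F)\ge-w_1$ on $B(x,w_1)$, and $v(\nabla F)\ge-\lambda$ on $B(x,r)$;
\item some bounded $k'$-derivation $D$ satisfies $Dx=t^\rho\epsilon$, with $\epsilon\in\OO^n$ and $\bar\epsilon\notin\langle\bar\epsilon_3,\dots,\bar\epsilon_n\rangle$.
\end{enumerate}
\end{defn}

By (1), a node satisfies $D_ax\in t^{w_a}(\epsilon_a+\mm^n)$ for $a\ge3$.

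\begin{prop}\label{nodes}
There is a node of type
$$(w_2,\ \ w_1+\alpha,\ \ w_2).$$
For some $\eta\in[0,\alpha/2]$ there is also a node of type
$$(w_3,\ \ w_1+\alpha+\beta-\eta,\ \ w_1+\beta+\eta).$$
\end{prop}

\parag{Proof} Let $\Pi$ be the affine plane through $p$ with directions $\mathbf e_1,\mathbf e_2$. Let $f$ be the restriction of $F$ to $\Pi$, and $f_1,f_2$ its partial derivatives.

\parag{Step 1} We construct the first node. The polynomial $u\mapsto F_0(p+t^{w_1}u\,\mathbf e_1)$ has integral coefficients. Suppose that its reduction has degree $\le1$. For small rational $\varepsilon>0$, the point $x=p+t^{w_1-\varepsilon}\zeta\,\mathbf e_1$ then has $v(F_0(x))\ge-\varepsilon$. With the derivations $\partial_\zeta,D_2,\dots,D_n$ it contradicts (E).

So the reduction has degree $\ge2$, and the same is true for the generic form $F$. Hence $f_1$ vanishes at a point $s\in p+t^{w_1}\OO\,\mathbf e_1$.

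If $\alpha=0$, the point $p$ is a node of the first type, and $v(\nabla F(s))\ge -w_2$. If $\alpha>0$, we have $D_as\in t^{w_a}(\epsilon_a+\mm^n)$ for $a\ge2$. The relations $f_1(s)=0$ and $v(D_a(F(s)))\ge0$ again give $v(\nabla F(s))\ge-w_2$. Since $v(F)\ge0$ on $B(s,w_1)$, Taylor's formula extends this bound to $B(s,w_1+\alpha)$. So $s$ is a node of the first type.

If $\beta=0$, the first node is also of the second type, with $\eta=0$: multiply its derivation by $t^\alpha$. Assume now that $\beta>0$. In particular $w_2>0$.

\parag{Step 2} The genericity of $F$ is used through the next lemma.

\begin{lemma}\label{generic}
Let $x\in\Pi$ have coordinates in a Gauss field over $L$. Suppose that $v(f(x))\ge c$ and $v(\nabla f(x))+v(x-p)\ge c$. Then $v(G)\ge c$ on $B(x,w_1)$ for all $G\in\mathcal B$, and so also for $G=F$.
\end{lemma}

\parag{Proof} The bounded derivation $\partial_{\xi_i}$ kills $p$. So
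$$G_i(x)=\partial_{\xi_i}\big(f(x)\big)-\sum_{a=1,2}f_a(x)\,\partial_{\xi_i}(x_a-p_a),$$
and $v(G(x))\ge c$ for all $G\in\mathcal B$. Now apply (\ref{stable}) and Taylor's formula, noting that $x_n=p_n$ is a unit. \fin

\parag{Step 3} We find a critical point of $f$. Let $C$ be the normalisation of an irreducible component of the affine curve $\{f_1=0\}$ through $s$. Let $Z$ be the connected component, containing a lift of $s$, of the subset $\{v(f_2)\ge-w_2\}$ of the Berkovich curve of $C$.

When $\alpha>0$ we make these choices as follows. The derivation $D_2$ kills the coefficients of $f$. So the analytic disc $y\mapsto\sigma_y(s)$ defined by $D_2$ lies in $\{f_1=0,\ v(f_2)\ge-w_2\}$, and we choose $C$ and $Z$ so that it lifts to $Z$. As $v(D_2s)=w_2<w_1$, we obtain:
\begin{equation}\label{long}
\text{if }\alpha>0,\text{ the image of }Z\text{ is contained in no ball }B(\cdot,w_1).
\end{equation}

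Let $\varepsilon\ge0$, and consider a path in $Z$ starting at $s$ on which $v(x-p)\ge w_2-\varepsilon$. We claim that $v(f)\ge-\varepsilon$ on this path. Otherwise R.2(b) gives a point of it with $f=t^c\zeta$ and $c<-\varepsilon$. There we would have $t^c=f_2\cdot\partial_\zeta(x_2-p_2)$, and the right side has valuation $\ge-\varepsilon$.

Next we claim that $v(x-p)\ge w_2$ on all of $Z$. Otherwise, for a small rational $\varepsilon\in(0,w_2)$, follow a path from $s$ up to the first point $x$ with $v(x-p)=w_2-\varepsilon$. By R.2(b) we have $x_a=p_a+t^{w_2-\varepsilon}\zeta$, for $a=1$ or $a=2$. By the first claim, lemma \ref{generic} applies to $x$ with $c=-\varepsilon$. So the point $x'=x+t^{w_1}\zeta'\mathbf e_{3-a}$ satisfies $v(F_0(x'))\ge-\varepsilon$. The derivations $\partial_\zeta,\partial_{\zeta'},D_3,\dots,D_n$ give a block triangular matrix at $x'$, whose determinant has valuation $A-\varepsilon$. This contradicts (E).

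So $Z$ is bounded. Hence $f_2$ is not constant on $C$, and $Z$ is a full connected component of $\{v(f_2)\ge -w_2\}$ on the projective model. By R.2(a), $f_2$ vanishes at a point of $Z$. Its image $q\in\Pi(L)$ satisfies
$$\nabla f(q)=0,\qquad v(q-p)\ge w_2,\qquad v(f(q))\ge0 .$$
By lemma \ref{generic}, $v(F)\ge0$ on $B(q,w_1)$.

\parag{Step 4} We thicken $q$. Let $\eta$ be the smaller of $\alpha/2$ and of $v(\mathrm{Hess}\,f(q))+2w_1$. Then $\eta\ge0$, and the polynomial
$$\psi(X):=t^{-3\eta}\big(f(q+t^{w_1+\eta}X)-f(q)\big)$$
has integral coefficients and a critical point at $0$. Put $\theta:=\alpha-2\eta$. We look for a point $X^*$ over $L\{\zeta\}$ such that
\begin{equation}\label{Xstar}
v(X^*)=v(\partial_\zeta X^*)=\beta,\qquad v(\nabla\psi(X^*))\ge\theta+\beta .
\end{equation}
If $\theta=0$, take $X^*=(0,t^\beta\zeta)$.

If $\theta>0$, some entry of the Hessian of $\psi$ at $0$ is a unit. So one partial derivative $\psi'$ of $\psi$ and one coordinate $Y$ form an isometric system of coordinates on the open bidisc $\mm^2$. Let $\chi(Y)$ be the restriction of the other partial derivative to $\{\psi'=0\}$.

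On $Z$ we have $v(\nabla\psi)\ge\theta$. By (\ref{long}) and connectedness, for each $c\in(0,\theta)$ there is a point of $Z$ with $v(X)=c$. At this point $v(\psi')\ge\theta$, hence $v(Y)=c$ and $v(\chi(Y))\ge\theta$. For $c$ outside a discrete set, $v(\chi(Y))$ is the least valuation of a term of the series. Letting $c\to0$, we see that all the coefficients of $\chi$ have valuation $\ge\theta$. Since $\chi(0)=0$, the point $X^*$ given by $\psi'=0$ and $Y=t^\beta\zeta$ satisfies (\ref{Xstar}).

\parag{Step 5} We check that $x:=q+t^{w_1+\eta}X^*$ is a node of the second type. Conditions (1) and (3), and the first half of (2), are clear.

By (\ref{Xstar}), $v(\nabla f(x))\ge\theta+\beta+2\eta-w_1=-w_3$. The vectors $\mathbf e_1,\mathbf e_2$ and $t^{-w_a}D_ax$, for $a\ge3$, form a basis of $\OO^n$, and $v(D_a(F(x)))\ge0$. So $v(\nabla F(x))\ge-w_3$.

Use the same basis for the Hessian of $F$ at $x$. Its block along $\Pi$ has valuation $\ge\eta-2w_1$, because $\psi$ is integral. Its other entries are read from $t^{-w_a}D_a(\nabla F(x))$, and have valuation $\ge-2w_3\ge\eta-2w_1$.

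Now expand $\nabla F$ on $B(x,w_1+\alpha+\beta-\eta)$. The linear term has valuation $\ge-w_1+\alpha+\beta=-w_3$. A term of order $j\ge2$ has valuation $\ge-w_1+j(\alpha+\beta-\eta)$, which is $\ge-w_3$ since $2\eta\le\alpha$. \fin

\section{Interpolation along a simplex.}

\subsection{The resultant as a determinant.}

Let $N$ be a large integer. Put $M:=(d-1)N$, and let $R_N$ be the dimension of the space of forms of degree $M$. In this section $O(1)$ denotes a quantity bounded independently of $N$. A vector is \emph{primitive} if its valuation is $0$.

\begin{lemma}\label{det}
There is a basis $(g_i)$ of the forms of degree $M$ over $k'$ with the following properties.
\begin{enumerate}[a)]
\item $v(g_i(x))\ge N\,v(\nabla F(x))-O(1)$ for all $i$ and all primitive $x$.
\item Its determinant in the monomial basis has valuation
$$R_N\Big(\frac{N\,v(\Disc\,F)}{n(d-1)^{n-1}}+O(1)\Big).$$
\end{enumerate}
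\end{lemma}

\parag{Proof} Let $U$ be the affine $\mathbb Q$-variety of the $n$-tuples $P$ of forms of degree $d-1$ with $\Res\,P\ne0$. Over $U$, the finitely many graded pieces $Q_j$ of $\OO_U[x]/(P)$ are projective modules. Lift them to $\OO_U[x]$. Since $P$ is a regular sequence, the forms of degree $M$ are the direct sum of the $Q_jP^\nu$, with $j+(d-1)|\nu|=M$.

The Picard group of $U$ is trivial, so we may fix generators of the line bundles $\det Q_j$. The determinant of this decomposition is then a unit on $U$. So it equals $c_N\Res^{l_N}$, with $c_N\in\mathbb Q^*$, and $v(c_N)=0$.

Restrict this identity to a line $\{\lambda P_0\}$ and compare the degrees in $\lambda$. The determinant does not depend on the lifts, and $|\nu|=N-O(1)$. We get $n(d-1)^{n-1}\,l_N=R_N(N+O(1))$.

Now take $P=\nabla F$, fix bases $(b)$ of the $Q_j$ at this point, and let the $g_i$ be the products $bP^\nu$. This gives b). By the Nullstellensatz, $v(\nabla F(x))$ is bounded on primitive vectors, and a) follows. \fin

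\subsection{A simplex of independent points.}

Let $K_0$ be a Gauss field over $L$ which contains the two nodes of proposition \ref{nodes}. Take $n$ disjoint copies of its variables over $k'$, and let $K$ be the Gauss field that they generate over $k'$. We obtain copies $K_1,\dots,K_n\subset K$ of $K_0$, and copies $p^1,\dots,p^n$ of $p$. A bounded $k'$-derivation of $K_i$ extends to a bounded derivation of $K$ which kills the other copies.

By (\ref{norm}) and algebraic independence, the coordinates of $\bar p^{\,l}$ are linearly independent over the field generated by the residue fields of the other copies. By induction on $r$ we get:

\bigskip

(GP) \quad If $\lambda_1,\dots,\lambda_r$ are independent linear forms over the residue field of $K_i$, and $l_1,\dots,l_r$ are distinct indices different from $i$, then $\det\big(\lambda_a(\bar p^{\,l_b})\big)\ne0$.

\bigskip

For the same reason, $p^1,\dots,p^n$ is a basis of $\OO^n$. Let $z_1,\dots,z_n$ be the dual coordinates. For $I\subset\{1,\dots,n\}$, let $V_I$ be the span of the $p^i$ with $i\in I$.

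We say that a form $g$ on $V_I$ has \emph{defect at most $c$} if
$$v(g(x))\ge N\,v(\nabla F(x))-c\quad\text{for all primitive }x\in V_I .$$

\begin{lemma}\label{divide}
Let $|I|=a+1\ge2$. Let $\mu$ be a product of $m$ of the variables $z_l$, $l\in I$, taken in cyclic order. If $\mu g$ has defect at most $c$ on $V_I$, then $g$ has defect at most $c+\frac{a}{a+1}\,m\,w_a+O(1)$.
\end{lemma}

\parag{Proof} Let $x\in V_I$ be primitive, and choose $i$ such that $z_i(x)$ is a unit. We use the copies in $K_i$ of the $\epsilon_b$ and the $D_b$. Apply (GP) to the first $a-1$ forms of the basis dual to $(\epsilon_b)$. By Cramer's rule, there are units $c_l$ such that
$$u:=\sum_{l\in I\setminus\{i\}}c_l\,p^l\ \in\ \OO\epsilon_a+\dots+\OO\epsilon_n .$$
So there is a bounded $k'$-derivation $D$ with $Dp^i=t^{w_a}u$, and $Dp^l=0$ for $l\ne i$. It preserves $V_I$. The points $\sigma_y(x)$ defined by $D$ are therefore primitive vectors of $V_I$, and $v(\nabla F)$ is constant on them.

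For $l\in I\setminus\{i\}$, the series $z_l(\sigma_yx)$ begins with
$$z_l(x)+y\,\big(D(z_l(x))+t^{w_a}c_l\,z_i(x)\big).$$
One of these two coefficients has valuation $\le w_a$. The series $z_i(\sigma_yx)$ has Gauss valuation $0$. So $\mu(\sigma_yx)$ has Gauss valuation $\le\frac a{a+1}mw_a+O(1)$. Additivity now gives the required lower bound for the Gauss valuation of $g(\sigma_yx)$, and hence for $v(g(x))$. \fin

\begin{lemma}\label{choose}
Let $I=\{i,j,l\}$, and let $(\lambda,r,\rho)$ be one of the two types of proposition \ref{nodes}. Let $\ell_1,\dots,\ell_m$ be integral linear forms on $V_I$, each congruent to $z_j$ or $z_l$ modulo $\mm$. Then there is a point $x'\in V_I$, congruent to $p^i$, which has property (2) of definition \ref{node} and satisfies
$$v\big(\ell_1(x')\cdots\ell_m(x')\big)\le m\rho+1 .$$
\end{lemma}

\parag{Proof} Let $x$ be the copy in $K_i$ of the node. Property (2) is preserved by isometric $k'$-automorphisms.

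We first move $x$ into $V_I$. There is nothing to do if $x=p^i$ or $n=3$. Otherwise, define $\sigma_y$ by the derivations $t^{w_3-w_a}D_a$, for $3\le a\le n-1$. The map
$$y\mapsto t^{-w_3}(\sigma_yx-x)\bmod V_I$$
is a power series with integral coefficients. By (GP), its linear part is invertible over $\OO$. So it is a bijection of open unit polydiscs. Since $v(x-p^i)>w_3$, there is a $y$ with $\sigma_yx\in V_I$.

Replace $x$ by this point, and conjugate the derivations by $\sigma_y$. This changes no reduction, and the derivations still kill $p^j$ and $p^l$.

Consider the lattice spanned by $x$, by the vector $\epsilon$ of condition (3), and by the $t^{-w_a}D_ax$ for $3\le a\le n-1$. It reduces to a hyperplane defined over the residue field of $K_i$. By (GP), this hyperplane contains neither $\bar p^{\,j}$ nor $\bar p^{\,l}$. As $\rho\ge w_3$, an integral combination $D$ of our derivations satisfies
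$$Dx=t^\rho\,(c_jp^j+c_lp^l+cx),\qquad c_j,c_l\in\OO^*,\quad c\in\OO .$$
This derivation preserves $V_I=\langle x,p^j,p^l\rangle$. On the disc $y\mapsto\sigma_y(x)$ that it defines, each $\ell_s$ has Gauss valuation $\le\rho$. A suitable point of this disc is the required $x'$. \fin

\subsection{The basic estimate.}

For real $X_1,X_2\ge0$, and $\tau:=8/15$, define $\lambda$, $r$ and $\rho$ by the following table.
$$
\begin{array}{c|c|c|c}
 & \lambda & r & \rho\\ \hline
X_1>2,\ X_2>\tau & w_1 & w_1 & w_2\\
X_1\le2,\ X_2>\tau & w_2 & w_1+\alpha & w_2\\
X_1>2,\ X_2\le\tau & w_1 & w_1 & w_2+\alpha+\beta+\eta\\
X_1\le2,\ X_2\le\tau & w_3 & w_1+\alpha+\beta-\eta & w_2+\alpha+\beta+\eta
\end{array}
$$
The first two lines correspond to the two balls around the first node. The last two correspond to those around the second node.

\begin{prop}\label{estimate}
Let $(b_0,\dots,b_{n-1})$ be uniformly distributed on the simplex $\{b_a\ge0,\ \sum b_a=1\}$. For every real $\Gamma>0$,
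$$\frac{v(\Disc\,F)}{n(d-1)^{n-1}}\ \ge\ -\,\E\Big[\lambda+(d-1)\Big(\frac12\,b_1r+\frac23\,b_2\rho+\sum_{a=3}^{n-1}\frac a{a+1}\,b_aw_a\Big)\Big],$$
where $\lambda,r,\rho$ are evaluated at $(X_1,X_2)=(\Gamma b_1,\Gamma b_2)$.
\end{prop}

\parag{Proof} Let $\ell_1,\ell_2,\dots$ be primitive linear forms on a subspace of $K^n$. Filter the forms of a given degree on this subspace by divisibility by $\ell_1\cdots\ell_m$. Division, followed by restriction to $\{\ell_{m+1}=0\}$, identifies the $m$-th graded piece with a space of forms on this hyperplane. This identification respects the integral structures.

By iterating, we obtain a complete flag in the forms of degree $M$. Its steps are indexed by the tuples $(m_{n-1},\dots,m_1)$ of sum $\le M$, and every non-zero form has a leading coefficient. We choose the linear forms as follows.
\begin{itemize}
\item On $V_I$, with $|I|=a+1\ge4$, take the $z_l$ for $l\in I$, in cyclic order. The index of the step is $m_a$.
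\item On $V_I$, with $|I|=3$, take forms congruent to the three $z_l$ in cyclic order. They are chosen inductively. The kernel of $\ell_{m_2+1}$ is spanned by two points $x',x''$, congruent to the two appropriate vertices. Each point is given by lemma \ref{choose}, applied to those of $\ell_1,\dots,\ell_{m_2}$ whose reduction vanishes at that vertex. We use the second type of node if $\Gamma m_2/M\le\tau$, and the first type otherwise. At both points,
$$v(\ell_1\cdots\ell_{m_2})\le\tfrac23\,m_2\,\rho+O(1).$$
\item On $\langle x',x''\rangle$, take alternately the two coordinates dual to $x',x''$. The index of the step is $m_1$, and the leading coefficient is a value at $x'$ or $x''$.
\end{itemize}

Let $g$ have defect $O(1)$, index $(m_{n-1},\dots,m_1)$ and leading coefficient $c$. By lemma \ref{divide}, the ternary form obtained from $g$ has defect at most $\sum_{a\ge3}\frac a{a+1}m_aw_a+O(1)$.

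Suppose, say, that $c$ is a value at $x'$. Restrict the ternary form to the disc $x'+t^r\OO x''$, on which $v(\nabla F)\ge-\lambda$. The restriction is the product of three factors:
\begin{itemize}
\item $\ell_1\cdots\ell_{m_2}$, of Gauss valuation $\le\frac23m_2\rho+O(1)$;
\item a power of the coordinate of the disc, of Gauss valuation $\frac12m_1r+O(1)$;
\item a polynomial with value $c$ at the centre, of Gauss valuation $\le v(c)$.
\end{itemize}
Hence
$$v(c)\ \ge\ -N\lambda-\frac12m_1r-\frac23m_2\rho-\sum_{a\ge3}\frac a{a+1}m_aw_a-O(1),$$
where $\lambda,r,\rho$ are evaluated at $(\Gamma m_1/M,\Gamma m_2/M)$.

By operations which are invertible over $\OO$, make the basis of lemma \ref{det} triangular for our flag. Its elements keep defect $O(1)$. The valuation of its determinant is the sum of the valuations of the leading coefficients. Divide by $NR_N$ and let $N\to\infty$. The resulting Riemann sums converge to the stated expectation. \fin

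\section{The inequality.}

\subsection{Proof of theorem \ref{technique}.}

Let $X_0,\dots,X_{n-1}$ be independent exponential random variables of mean $1$. Their sum $\Gamma$ has mean $n$. The vector $(X_a/\Gamma)$ is uniform on the simplex and independent of $\Gamma$. Multiply the inequality of proposition \ref{estimate} by $\Gamma$, and average over $\Gamma$. We obtain
$$\frac{v(\Disc\,F)}{(d-1)^{n-1}}\ge-\E[\Gamma\lambda]-(d-1)\,S,$$
where
$$S:=\E\Big[\frac12X_1r+\frac23X_2\rho\Big]+\sum_{a\ge3}\frac a{a+1}\,w_a .$$
As $\lambda\ge0$ depends only on $X_1$ and $X_2$, we have $\E[\Gamma\lambda]=(n-1)\,\E[\lambda]+\E[(X_1+X_2-1)\lambda]$. Since $n\le d$, it follows that
\begin{equation}\label{avg}
\frac{v(\Disc\,F)}{(d-1)^{n-1}}\ \ge\ -(d-1)\big(\E[\lambda]+S\big)-\E\big[(X_1+X_2-1)\lambda\big].
\end{equation}

\begin{lemma}
We have $\E[\lambda]+S\le A$ and $\E[(X_1+X_2-1)\lambda]\le\frac35A$.
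\end{lemma}

\parag{Proof} Put
\begin{align*}
P_1&:=\Pr(X_1\le2)=1-e^{-2}, & Q_1&:=\E[X_1\mathbf 1_{X_1\le2}]=1-3e^{-2},\\
P_2&:=\Pr(X_2\le\tau)=1-e^{-\tau}, & Q_2&:=\E[X_2\mathbf 1_{X_2\le\tau}]=1-(1+\tau)e^{-\tau}.
\end{align*}
The table gives
\begin{align*}
\E[\lambda]&=w_1-P_1\alpha-P_1P_2\,\beta,\\
S&=\sum_{a\ge1}\frac a{a+1}w_a+\frac{Q_1}2\big(\alpha+P_2(\beta-\eta)\big)+\frac23Q_2(\alpha+\beta+\eta).
\end{align*}
We also have
$$\sum_{a\ge1}\frac{w_a}{a+1}-w_1\ \ge\ -\frac{w_1}2+\frac{w_2}3+\frac{w_3}4\ =\ \frac{w_3}{12}-\frac\beta6-\frac\alpha2,$$
and $P_1-Q_1/2=(1+e^{-2})/2$. So $A-\E[\lambda]-S$ is at least
$$\alpha\Big(\frac{e^{-2}}2-\frac23Q_2\Big)+\beta\Big(\frac{1+e^{-2}}2P_2-\frac23Q_2-\frac16\Big)+\eta\Big(\frac{Q_1P_2}2-\frac23Q_2\Big).$$
Now $e^{-2}=0.135335\ldots$ and $e^{-8/15}=0.586646\ldots$ Hence $P_2>0.4133$ and $\frac23Q_2<0.0670$, while
$$\frac{e^{-2}}2>0.0676,\qquad \frac{1+e^{-2}}2P_2-\frac16>0.0678,\qquad \frac{Q_1P_2}2>0.12 .$$
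The three coefficients are positive. This proves the first assertion.

For the second, write $\lambda=w_3+\beta\,\mathbf 1_{\{X_1>2\text{ or }X_2>\tau\}}+\alpha\,\mathbf 1_{X_1>2}$. The positive part of $X_1+X_2-1$ has mean $3/e$, and $\E[(X_1+X_2-1)\mathbf 1_{X_1>2}]=3/e^2$. So
$$\E[(X_1+X_2-1)\lambda]\le w_3+\frac3e\,\beta+\frac3{e^2}\,\alpha\le\frac35(3w_3+2\beta+\alpha)\le\frac35A .$$
\fin

\parag{End of the proof} When $w_1>0$, we have $A>0$, and (\ref{avg}) gives
$$v(\Disc\,F_0)\ \ge\ v(\Disc\,F)\ \ge\ -\Big(d-\frac25\Big)(d-1)^{n-1}A .$$
So $\kappa\,v(\Disc\,F_0)+m(F_0)>0$. When $w_1=0$, we saw in section 2.2 that this number is $\ge0$, and that it vanishes only in the case of potential good reduction. Conversely, a form with good reduction has unit discriminant and $\gamma=1$, so the number vanishes. Lemma \ref{min} completes the proof. \fin

\subsection{Estimate of the volume.}

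We prove theorem \ref{volume}. Here $d>n$, and $C$ denotes constants which do not depend on $F$.

\parag{Step 1} We reduce to a compact set of forms. Fix a hermitian norm on the forms of degree $d$ which is invariant under $U(n)$ and under conjugation. Let $\mathcal M$ be the set of real forms of norm $1$ which have least norm in their $SL_n(\C)$-orbit. It is compact and semi-algebraic, and contains no nullform.

The action of $SL_n$ on non-singular forms is proper ([M-F-K.94], ch.~4, \S2). So the $SL_n(\R)$-orbit of a non-singular real form contains a form of least norm. By conjugation symmetry, this form is a critical point of the norm on the complex orbit. It is therefore minimal there [K-N.79]. By invariance, it suffices to prove the theorem for $F\in\mathcal M$.

Let $F_t$ be a semi-algebraic arc in $\mathcal M$, with $0\ne\Disc\,F_t\to0$. It does not have potential good reduction. Otherwise it would be $SL_n$-equivalent to $cG$, with $G$ integral and $v(c)>0$. Every invariant of positive degree would then vanish at its limit, which would be a nullform. So theorem \ref{technique} and lemma \ref{min} give
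\begin{equation}\label{strict}
m(F_t)>-\kappa\,v(\Disc\,F_t).
\end{equation}

\parag{Step 2} We replace the volume by a semi-algebraic function. Put
$$S(F,r):=\{x\in\R^n\ :\ 1\le\|x\|\le2,\ |F(x)|\le r\}.$$
Let $g_n$ be its indicator function, and define successively
$$g_{i-1}(x_1,\dots,x_{i-1}):=\sup_{-2\le a<b\le2}\ (b-a)\inf_{a\le x_i\le b}g_i(x_1,\dots,x_i).$$
The number $\mu(F,r):=g_0$ is a semi-algebraic function of $(F,r)$, and $\mu(F,r)\le\vol\,S(F,r)$.

In the variable $x_i$, the set $\{g_i\ge c\}$ is a union of a bounded number of points and intervals, each of length $\le g_{i-1}/c$. So $\int g_i^\theta\,dx_i\le C_\theta\,g_{i-1}^\theta$ for $0<\theta<1$. Hence
\begin{equation}\label{weak}
\vol\,S(F,r)\le C_\theta\ \mu(F,r)^\theta\qquad(0<\theta<1).
\end{equation}

\parag{Step 3} For $c=n/d$ and for $c=1$, put
$$H_c(t):=\sup\{r^{-c}\mu(F,r)\ :\ F\in\mathcal M,\ |\Disc\,F|\ge t,\ r>0\}.$$
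This is finite, because $\vol\,S(F,r)=O(\min(r,1))$ uniformly on a compact set of non-singular forms. It is semi-algebraic, so it grows like a power $t^{-b_c}$ as $t\to0$.

\begin{lemma}
We have $b_{n/d}<\kappa$.
\end{lemma}

\parag{Proof} Choose a semi-algebraic arc $(F_t,r_t)$ which realises at least half of the supremum. Regard it as a point over the real closed field $R_0$ of algebraic Puiseux series. The definitions of step 2 hold over every real closed extension, by the Tarski--Seidenberg principle; see [B-C-R.98].

Construct $x_1,\dots,x_n$ successively. Given $x_1,\dots,x_{i-1}\in R_{i-1}$, choose $a_i<b_i$ in $R_{i-1}$ which realise at least half of the supremum defining $g_{i-1}$. Put $x_i:=a_i+(b_i-a_i)\zeta_i$. Here $\zeta_i\in(0,1)$ is a new transcendental element adjoined to the field of coefficients of the Puiseux series, and $R_i$ is the real closure of $R_{i-1}(\zeta_i)$.

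We obtain $|F_t(x)|\le r_t$ and $\prod(b_i-a_i)\ge2^{-n}\mu(F_t,r_t)$. For the $t$-adic valuation, the $\zeta_i$ are Gauss variables. The matrix $(\partial x_i/\partial\zeta_j)$ is triangular, with diagonal entries $b_i-a_i$. So we have a frame, and
$$m(F_t)\le v\big(r_t^{-n/d}\mu(F_t,r_t)\big)=-b_{n/d}.$$
Now $0\le v(\Disc\,F_t)\le1$. If this valuation is $0$, then $m(F_t)=0$. Otherwise (\ref{strict}) gives $m(F_t)>-\kappa$. \fin

\parag{Step 4} Write $\Delta:=|\Disc\,F|$, which is bounded on $\mathcal M$. By (\ref{weak}), for $0<s<1$,
$$\vol\,S(F,r)\le C\,\big(\Delta^{-b_{n/d}}\,r^{n/d}\big)^{(1-s)\theta}\,\big(\Delta^{-b_1}\,r\big)^{s\theta}.$$
By the lemma, we can take $s$ so small that $(1-s)b_{n/d}+sb_1\le\kappa$. Since $n<d$, we can then take $\theta$ so close to $1$ that the exponent of $r$ is $n/d+\varepsilon$, with $\varepsilon>0$. This gives $\vol\,S(F,r)\le C\Delta^{-\kappa}r^{n/d+\varepsilon}$. Finally, by (\ref{polar}),
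$$V(F)=C\int_0^\infty r^{-n/d-1}\,\vol\,S(F,r)\,dr\ \le\ C\,\Delta^{-\kappa},$$
where for $r\ge1$ we use that $\vol\,S(F,r)$ is bounded. \fin

\subsection{Examples.}

\parag{Example 1} For plane cubics, theorem \ref{technique} reads $\mathrm{ord}_t\,\Disc\ge12(1-\gamma)$. The family $y^2z-x^3-tz^3$ has $\gamma=5/6$, and its discriminant has order $2$. There is equality, and the family has potential good reduction. A general smoothing of a nodal cubic has $\gamma=1$ and order $1$.

\parag{Example 2} Let $n=d=4$ and $F=Q^2+tR$, with $Q$ a smooth quadric and $R$ a general quartic. The threshold $\gamma=1/2$ is computed along the quadric, and the theorem gives $\mathrm{ord}_t\,\Disc>54$.

We can check this directly. The complement of $\{QR=0\}$ in $\mathbb P^3$ has Euler characteristic $4-4-24-16=-40$. So the other singular members of the pencil account for $40$ of the $108$ zeros of the discriminant, and its order at $t=0$ is $68$.

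\parag{Remark} In example 2 the special fibre is semistable. So no linear change of variables explains the vanishing of the discriminant. This is the case $w_1>0$, for which sections 2.3 and 3 are needed.

\section{References.}

\begin{enumerate}
\item{[B.94]} Bean, M. A. \textit{An isoperimetric inequality for the area of plane regions defined by binary forms,} Compositio Math. 92 (1994), p.~115--131. Announced in arXiv:math/9410213.

\item{[B-T.96]} Bean, M. A. and Thunder, J. L. \textit{Isoperimetric inequalities for volumes associated with decomposable forms,} J. London Math. Soc. 54 (1996), p.~39--49.

\item{[Be.90]} Berkovich, V. \textit{Spectral theory and analytic geometry over non-Archimedean fields,} Amer. Math. Soc. (1990).

\item{[B-C-R.98]} Bochnak, J., Coste, M. and Roy, M.-F. \textit{Real algebraic geometry,} Springer (1998).

\item{[D-R.07]} DeMarco, L. and Rumely, R. \textit{Transfinite diameter and the resultant,} J. reine angew. Math. 611 (2007), p.~145--161.

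\item{[dF-E-M.04]} de Fernex, T., Ein, L. and Musta\c t\u a, M. \textit{Multiplicities and log canonical threshold,} J. Algebraic Geom. 13 (2004), p.~603--615.

\item{[G-K-Z.94]} Gelfand, I. M., Kapranov, M. M. and Zelevinsky, A. V. \textit{Discriminants, resultants, and multidimensional determinants,} Birkh\"auser (1994).

\item{[K-N.79]} Kempf, G. and Ness, L. \textit{The length of vectors in representation spaces,} Lecture Notes in Math. 732, Springer (1979), p.~233--243.

\item{[M.33]} Mahler, K. \textit{Zur Approximation algebraischer Zahlen III,} Acta Math. 62 (1933), p.~91--166.

\item{[M-F-K.94]} Mumford, D., Fogarty, J. and Kirwan, F. \textit{Geometric invariant theory,} third edition, Springer (1994).

\item{[M-N.15]} Musta\c t\u a, M. and Nicaise, J. \textit{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton,} Algebraic Geometry 2 (2015), p.~365--404.

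\item{[P.26]} Park, S. G. \textit{Indeterminacy of period map and Griffiths heights for hypersurfaces,} arXiv:2610.34429.

\item{[S.24]} Stewart, C. L. \textit{On the number of solutions of decomposable form inequalities,} arXiv:2410.01097.

\item{[Te.16]} Temkin, M. \textit{Metrization of differential pluriforms on Berkovich analytic spaces,} in Nonarchimedean and tropical geometry, Springer (2016), p.~195--285.

\item{[T.01]} Thunder, J. L. \textit{Decomposable form inequalities,} Ann. of Math. 153 (2001), p.~767--804.

\item{[Z.75]} Zaharjuta, V. P. \textit{Transfinite diameter, \v Ceby\v sev constants, and capacity for compacta in $\C^n$,} Math. USSR Sbornik 25 (1975), p.~350--364.
\end{enumerate}

\end{document}
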